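\documentclass[11pt]{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage[hidelinks]{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\prim}{\mathrm{prim}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\gr}{\operatorname{gr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{The Very General Cubic Sevenfold\\ Has No Associated Calabi--Yau Variety}
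\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The middle cohomology of a smooth cubic sevenfold has Hodge numbers
\((1,84,84,1)\) and varies like that of a complete family of Calabi--Yau
threefolds.  We prove that, for a very general cubic sevenfold, this rational
Hodge structure does not occur in the third cohomology of any Calabi--Yau
threefold, or of any resolution of a projective klt variety with numerically
trivial canonical class, of any dimension.  The analogous statement holds for
all Fano complete intersections of Calabi--Yau type whose largest degree is
divisible by three.  The only exception is the cubic fourfold, whose Hodge
structure is carried by its variety of lines.

The obstruction lies on the boundary of moduli.  Each of these families has a
degeneration whose limit mixed Hodge structure has the primitive cohomology
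of a very general cubic fourfold, of rank twenty-two, as a subquotient.  For a
degeneration of Calabi--Yau varieties, the corresponding subquotient comes from
a projective \(K3\) surface and has rank at most twenty-one.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

\subsection*{The problem and the main theorem}

We work over \(\C\), and cohomology has rational coefficients unless stated
otherwise.  Fix integers
\[
  d\geq3,\qquad k\geq2,\qquad r\geq0,\qquad 2\leq e_1,\ldots,e_r<d,
\]
and put
\[
  N:=e_1+\cdots+e_r+kd,
  \qquad
  c:=N-r-2k .
\]
Let \(\mathcal P\) be the vector space of tuples \(\bff=(f_1,\ldots,f_r,f)\)
of forms of degrees \(e_1,\ldots,e_r,d\) in \(N\) variables.  Let
\(\mathcal P^\circ\subset\mathcal P\) be the open set on which the \(r+1\)
hypersurfaces are smooth and meet transversely.  For
\(\bff\in\mathcal P^\circ\), the complete intersection
\[
  X=X_{\bff}:=V(f_1,\ldots,f_r,f)\subset\PP^{N-1}
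\]
is a Fano manifold of \emph{Calabi--Yau type}: the Hodge structure
\[
  H_X:=H^{N-r-2}_{\prim}(X)(k-1)
\]
is effective of weight \(c\), with \(h^{c,0}=1\).  Since
\(c=k(d-2)+\sum(e_i-1)\), the cubic fourfold is the only case with \(c=2\).
The cases with \(c=3\) are the cubic sevenfold and the intersection of a
quadric and a cubic in \(\PP^7\).

Write \(H_X^{\tr}\) for the smallest Hodge substructure of \(H_X\) whose
complexification contains \(H^{c,0}\).  By a \emph{\(K\)-trivial variety} we
mean a normal projective variety with klt singularities and numerically
trivial canonical class.

\begin{definition}
\label{def:associated}
A \(K\)-trivial variety \(Y\) is \emph{associated} with \(X\) if there is an
embedding of rational Hodge structures
\(H_X^{\tr}\hookrightarrow H^c(\widetilde Y)\), where \(\widetilde Y\) is a
projective resolution of \(Y\).
\end{definition}

No compatibility with lattices or polarizations is required.  The definition
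is a weak form, in arbitrary weight, of Hassett's notion of a \(K3\) surface
associated with a cubic fourfold \cite{Has00}.

The cubic sevenfold entered mirror symmetry as a substitute for the missing
mirror of a rigid Calabi--Yau threefold \cite{CDP93}.  A literal mirror would
have \(h^{1,1}=0\) and cannot be K\"ahler.  This argument says nothing about
Calabi--Yau threefolds with the same periods and a different value of
\(h^{1,1}\).  The problem considered here is whether such a threefold exists.

For a smooth cubic form \(g\) in six variables, put
\[
  P_g:=H^4_{\prim}\bigl(V(g)\bigr)(1),
  \qquad
  T_g:=P_g^{\tr}.
\]
Assume that \(3\mid d\).  Divide the \(N\) variables into six blocks of size
\(d/3\), then \(k-2\) blocks of size \(d\), and finally \(r\) blocks of sizes
\(e_1,\ldots,e_r\).  Denote the products of the variables in these blocks by
\(m_1,\ldots,m_6\), by \(p_1,\ldots,p_{k-2}\), and by \(q_1,\ldots,q_r\).  Set
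\begin{equation}
\label{eq:boundary-tuple}
  \bff_g:=\bigl(q_1,\ldots,q_r,\;
  g(m_1,\ldots,m_6)+p_1+\cdots+p_{k-2}\bigr)\in\mathcal P .
\end{equation}
Table~\ref{tab:cases} gives some examples.  Throughout, \emph{very general}
means outside a countable union of proper closed subvarieties.

\begin{theoremA}[Nonexistence of associated Calabi--Yau varieties]
Assume that \(3\mid d\).
\begin{enumerate}
\item Let \(Z\subset\mathcal P^\circ\) be an irreducible subvariety whose
closure in \(\mathcal P\) contains \(\bff_g\).  Suppose that \(T_g\) does not
embed in \(H^2(S)\) for any projective \(K3\) surface \(S\).  Then, for very
general \(\bff\in Z\), no \(K\)-trivial variety of dimension \(c\) is
associated with \(X_{\bff}\).

\item A very general \(X\) has no associated \(K\)-trivial variety of
dimension \(c\).  In particular, a very general cubic sevenfold has no
associated Calabi--Yau threefold.

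\item If \(c\geq3\), a very general \(X\) has no associated \(K\)-trivial
variety of any dimension.

\item Fix \(g\), and let \(h\) be a very general ternary cubic.  The cubic
sevenfold
\[
  V\bigl(g(x_1,\ldots,x_6)+h(x_7,x_8,x_9)\bigr)
\]
has an associated \(K\)-trivial threefold if and only if \(T_g\) embeds in
\(H^2(S)\) for some projective \(K3\) surface \(S\).
\end{enumerate}
\end{theoremA}

The condition \(c\geq3\) in item~(3) is necessary, because the variety of
lines on a cubic fourfold is an associated hyperk\"ahler fourfold
\cite{BD85}.  Item~(3) applies to the cubics of every dimension
\(7,10,13,\ldots\).

\begin{table}[ht]
\centering
\small
\begin{tabular}{@{}lccl@{}}
\toprule
\(X\) & \((r,k,d)\) & \(c\) & \(\bff_g\)\\
\midrule
cubic sevenfold & \((0,3,3)\) & 3 & \(g(x_1,\ldots,x_6)+x_7x_8x_9\)\\
\((2,3)\) fivefold & \((1,2,3)\) & 3 & \(\bigl(x_7x_8,\ g(x_1,\ldots,x_6)\bigr)\)\\
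cubic tenfold & \((0,4,3)\) & 4 & \(g(x_1,\ldots,x_6)+x_7x_8x_9+x_{10}x_{11}x_{12}\)\\
\((2,2,3)\) sixfold & \((2,2,3)\) & 4 & \(\bigl(x_7x_8,\ x_9x_{10},\ g(x_1,\ldots,x_6)\bigr)\)\\
sextic tenfold & \((0,2,6)\) & 8 & \(g(x_1x_2,x_3x_4,\ldots,x_{11}x_{12})\)\\
\bottomrule
\end{tabular}
\caption{Some families covered by Theorem~A and their degenerate members.}
\label{tab:cases}
\end{table}

\medskip
\noindent\textbf{Logical architecture.}
The proof compares two limit mixed Hodge structures.
Proposition~\ref{prop:fano-limit} shows that every degeneration to
\(\bff_g\) has \(T_g(2-c)\) as a subquotient of its limit.
Proposition~\ref{prop:cy-limit} shows that such a subquotient, in a
degeneration of \(K\)-trivial \(c\)-folds, comes from a projective \(K3\)
surface.  Lemma~\ref{lem:spreading} arranges associated varieties in
algebraic families, so that both propositions can be applied over one curve.

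\subsection*{Proof map for Theorem~A}

Item~(1) is Theorem~\ref{thm:boundary-obstruction}.  Items~(2) and~(4) are
Corollaries~\ref{cor:very-general} and~\ref{cor:sum}.  Item~(3) is
Theorem~\ref{thm:any-dimension}; it is reduced to item~(2) by the
decomposition theorem for \(K\)-trivial varieties and
Lemma~\ref{lem:tensor}.

\subsection*{Why the obstruction is found on the boundary}

For a very general cubic fourfold, \(T_g\) is irreducible of rank \(22\),
whereas a projective \(K3\) surface has transcendental rank at most \(21\).
A rank count of this kind is not available for the cubic sevenfold: quintic
threefolds already have \(h^{2,1}=101>84\).  Its periods also have the
familiar local properties of Calabi--Yau periods.  They sweep out a Lagrangian
cone, and the intermediate Jacobians form an integrable system \cite{IM15}.
Degeneration lowers the level of the Hodge structure from \(c\) to \(2\), and
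there the rank count applies again.

\subsection*{Relation to earlier work and organization of the paper}

Manifolds of Calabi--Yau type were studied systematically by Iliev and
Manivel \cite{IM15}.  Their resemblance to Calabi--Yau threefolds extends to
Griffiths groups \cite{AC94,FIK12} and to derived categories \cite{Abu18}.
The closest work on their degenerations is that of Park \cite{Par25}.  The
question answered here is implicit in this literature, and we know of no
earlier answer for any family with \(c\geq3\).

Section~\ref{sec:preliminaries} fixes the Hodge-theoretic conventions.
Sections~\ref{sec:fano-limit} and~\ref{sec:cy-limit} study the two limits, and
Section~\ref{sec:obstruction} compares them.
Section~\ref{sec:any-dimension} removes the restriction on the dimension.
Section~\ref{sec:comparison} separates the new results from the known
ingredients and lists the cases left open.

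\section{Hodge structures of Calabi--Yau type and their limits}
\label{sec:preliminaries}

All pure Hodge structures below are polarizable, hence semisimple.  In
particular, \(H_X^{\tr}\) and \(T_g\) are irreducible.

\subsection{Hodge numbers of the partial intersections}

Write \((d_1,\ldots,d_{r+1})=(e_1,\ldots,e_r,d)\).  For
\(\bff\in\mathcal P^\circ\) and \(I\subset\{1,\ldots,r+1\}\), let \(X_I\) be
the intersection of the corresponding hypersurfaces.  Its dimension is
\(n_I=N-1-|I|\).

\begin{lemma}
\label{lem:hodge-numbers}
The Hodge structure \(H_X\) is effective, with \(h^{c,0}=1\).  If \(I\) is a
nonempty proper subset, then \(H^{n_I-q,q}_{\prim}(X_I)=0\) for \(q\leq k-1\).
\end{lemma}

\begin{proof}
By the Jacobian ring description \cite{Gri69,Dim95}, the space
\(H^{n_I-q,q}_{\prim}(X_I)\) is a quotient of
\[
  \bigoplus_{a\in\mathbb Z_{\geq0}^I,\ \sum a_i=q}
  \C[x_1,\ldots,x_N]_{\delta(a)},
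  \qquad
  \delta(a):=\sum_{i\in I}(a_i+1)d_i-N .
\]
For \(q\leq k-1\), one has \(\delta(a)\leq0\).  Equality holds only if \(I\)
is the full set and \(a=(0,\ldots,0,k-1)\).  The Hodge number in this last
case is nonzero by Deligne's formula for the Hodge level of a complete
intersection \cite[Th\'eor\`eme~2.5]{Del73}.
\end{proof}

\subsection{Passing to covers}

\begin{lemma}
\label{lem:cover}
Let \(Y'\dashrightarrow Y\) be a dominant rational map of smooth projective
varieties, and let \(H\subset H^c(Y)\) be irreducible with
\(H^{c,0}\neq0\).  Then \(H\) embeds in \(H^c(Y')\).
\end{lemma}

\begin{proof}
Resolve the map by a birational morphism \(Y''\to Y'\) from a smooth
projective variety.  Then \(H\) embeds in \(H^c(Y'')=H^c(Y')\oplus R\).  Since
\(R^{c,0}=0\), the projection of \(H\) to \(H^c(Y')\) is nonzero, hence
injective.
\end{proof}

Thus Definition~\ref{def:associated} is independent of the resolution, and it
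is preserved by passing to a \(K\)-trivial finite cover.  We use the following
form of the decomposition theorem \cite[Theorem~1.5]{HP19}.

\begin{theorem}[Decomposition theorem]
\label{thm:decomposition}
Every \(K\)-trivial variety has a finite cover
\(A\times\prod Y_i\times\prod Z_j\) whose factors are projective, with
canonical singularities and trivial canonical bundle.  Here \(A\) is abelian,
the algebra of reflexive forms on \(Y_i\) is generated by a volume form, and
that on \(Z_j\) is generated by a symplectic form.
\end{theorem}

In particular, we may always assume that an associated variety has canonical
singularities and trivial canonical bundle.

\subsection{Limit mixed Hodge structures}

A \emph{pointed curve} is a smooth connected algebraic curve \(C\) with a
point \(0\), and \(C^\circ:=C\setminus\{0\}\).  We freely shrink \(C\) around
\(0\) and make finite base changes, so that all local monodromies are
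unipotent.

An admissible variation of mixed Hodge structure \(\V\) on \(C^\circ\) has a
limit mixed Hodge structure \(\V_{\lim}\), given by the nearby cycles for a
local parameter at \(0\); see \cite{Sai90,PS08}.  The functor
\(\V\mapsto\V_{\lim}\) is exact and preserves the dimension of each \(F^p\).
A \emph{factor} of a mixed Hodge structure is an irreducible subquotient.  The
factors of \(\V_{\lim}\) are unchanged by base change.

\section{Cubic fourfolds in the limit}
\label{sec:fano-limit}

We work with complements of affine cones.  If \(F\) is a nonconstant form in
\(n\) variables, then \(\PP^{n-1}\setminus V(F)\) is affine of dimension
\(n-1\).  The Gysin sequence of the tautological \(\Gm\)-bundle therefore
gives
\begin{equation}
\label{eq:cone}
  H^n\bigl(\A^n\setminus V(F)\bigr)
  \simeq
  H^{n-1}\bigl(\PP^{n-1}\setminus V(F)\bigr)(-1).
\end{equation}

\subsection{Adding hyperbolic quadratic terms}

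For \(j\geq0\), put
\[
  G_j:=g(m_1,\ldots,m_6)+u_1v_1+\cdots+u_jv_j,
  \qquad
  M_j:=\{G_j\neq0\}\subset\A^{6+2j},
\]
where the \(m_i,u_i,v_i\) are independent variables.  Let \(\mu_j\) be the
standard volume form on \(\A^{6+2j}\), and set
\(\omega_j:=\mu_j/G_j^{\,j+2}\).

\begin{lemma}
\label{lem:knorrer}
There is an isomorphism of mixed Hodge structures
\[
  H^{6+2j}(M_j)\simeq P_g(-3-j)
\]
under which \([\omega_j]\) spans the line \(P_g^{2,0}\).
\end{lemma}

\begin{proof}
For \(j=0\), combine \eqref{eq:cone} with the residue isomorphism
\[
  H^5\bigl(\PP^5\setminus V(g)\bigr)\simeq H^4_{\prim}\bigl(V(g)\bigr)(-1).
\]
The class \([\omega_0]\) maps to a nonzero multiple of the residue of
\(\Omega/g^2\), where \(\Omega\) is the contraction of \(\mu_0\) with the
Euler field.  This residue spans \(H^{3,1}(V(g))\) by \cite{Gri69}.

Let \(j\geq1\), and consider the smooth divisor
\[
  D:=\{v_j=0\}\simeq M_{j-1}\times\A^1
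\]
in \(M_j\).  Using \(v_j\) and \(G_j\) as coordinates, we find
\(M_j\setminus D\simeq\A^{4+2j}\times\Gm^2\).  This variety has no cohomology
above degree two, so the Gysin map
\[
  H^{4+2j}(M_{j-1})(-1)\longrightarrow H^{6+2j}(M_j)
\]
is an isomorphism.  The logarithmic form
\[
  \eta:=G_j^{-j-1}\,\mu_{j-1}\wedge\frac{dv_j}{v_j}
\]
has residue \(\pm\omega_{j-1}\) along \(D\), and \(d\eta=\pm(j+1)\omega_j\).
Up to a nonzero constant, the Gysin map is the connecting map of the residue
sequence.  It therefore sends \([\omega_{j-1}]\) to a nonzero multiple of
\([\omega_j]\).
\end{proof}

\subsection{Specialization of the complements}

Let \(t\mapsto\bff_t\) be a morphism from a pointed curve \(C\) to
\(\mathcal P\) such that
\begin{equation}
\label{eq:arc}
  \bff_0=\bff_g,
  \qquad
  \bff_t\in\mathcal P^\circ\quad(t\in C^\circ).
\end{equation}
Let \(F_t\) be the product of the entries of \(\bff_t\), and put
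\(U_t:=\A^N\setminus V(F_t)\).  These varieties are the fibers of a smooth
morphism \(\mathcal U\to C\).  Over \(C^\circ\), the groups \(H^N(U_t)\) form
an admissible variation \(\V\), by \eqref{eq:cone} and the normal crossing
condition.

\begin{lemma}
\label{lem:specialization}
There is a surjective morphism of mixed Hodge structures
\(\V_{\lim}\to H^N(U_0)\).
\end{lemma}

\begin{proof}
Let \(\iota:\mathcal U\hookrightarrow\PP^N\times C\) be the open embedding,
and let \(\psi\) denote nearby cycles at \(0\).  Since \(\psi\) commutes with
proper direct image,
\[
  \V_{\lim}=H^N\bigl(\PP^N\times\{0\},\,\psi R\iota_*\Q\bigr).
\]
The restriction of \(\psi R\iota_*\Q\) to \(U_0\) is \(\Q\), because
\(\mathcal U\to C\) is smooth.  Restriction thus defines the required map.
These identifications hold for mixed Hodge modules \cite{Sai90}, so the map
is a morphism of mixed Hodge structures.

A compact \(N\)-cycle \(\gamma\) in \(U_0\) lies in \(U_t\) for all small
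\(t\), and the transpose of our map sends \([\gamma]\) to its class in
\(H_N(U_t)\).  Suppose that this class is zero for small \(t\neq0\).  For
every polynomial \(Q\) and every \(\ell\geq0\), we obtain
\[
  \int_\gamma\frac{Q\,dx}{F_0^\ell}
  =\lim_{t\to0}\int_\gamma\frac{Q\,dx}{F_t^\ell}=0,
  \qquad
  dx:=dx_1\wedge\cdots\wedge dx_N .
\]
By the algebraic de Rham theorem, the forms \(Q\,dx/F_0^\ell\) represent all
of \(H^N(U_0,\C)\).  Hence \([\gamma]=0\), and the transpose is injective.
\end{proof}

\begin{proposition}[The limit at \(\bff_g\)]
\label{prop:fano-limit}
Let \(\HH\) be the variation on \(C^\circ\) with fibers \(H_{X_{\bff_t}}\),
for a family as in \eqref{eq:arc}.  Then \(T_g(2-c)\) is a factor of
\(\HH_{\lim}\).
\end{proposition}

\begin{proof}
We first find \(T_g\) in the cohomology of \(U_0\).  Distinguish one variable
in each monomial \(m_i\) and two variables in each monomial \(p_j\).  Denote
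the remaining variables by \(z_1,\ldots,z_b\), where
\[
  b=N-2k-2.
\]
Let \(v_j\) be one of the distinguished variables of \(p_j\), and put
\(u_j:=p_j/v_j\).  On the open set \(z_1\cdots z_b\neq0\), the functions
\(m_i,u_j,v_j,z_l\) are coordinates.  They identify
\(U_0\cap\{z_1\cdots z_b\neq0\}\) with \(M_{k-2}\times\Gm^b\).  The last entry
of \(\bff_g\) becomes \(G_{k-2}\), and
\begin{equation}
\label{eq:product-form}
  \frac{dx}{q_1\cdots q_r\,G_{k-2}^{\,k}}
  =\pm\,\omega_{k-2}\wedge
  \frac{dz_1}{z_1}\wedge\cdots\wedge\frac{dz_b}{z_b}.
\end{equation}
By the K\"unneth formula and Lemma~\ref{lem:knorrer}, restriction gives a
morphism
\[
  H^N(U_0)\longrightarrow
  H^{2k+2}(M_{k-2})\otimes H^b(\Gm^b)
  \simeq P_g(k+1-N).
\]
The left side of \eqref{eq:product-form} is regular on all of \(U_0\).  The
complexified image therefore contains \(P_g^{2,0}\), so the image contains
\(T_g(k+1-N)\).  By Lemma~\ref{lem:specialization}, this Hodge structure is a
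factor of \(\V_{\lim}\).  It is not of Tate type, and it has
\(F^{N-k+1}\neq0\).

Now apply \eqref{eq:cone} and the weight spectral sequence for the complement
of a normal crossing divisor.  The weight-graded pieces of \(\V\) are
subquotients of sums of the variations
\[
  H^{n_I}(X_I)(-|I|-1),
  \qquad I\subset\{1,\ldots,r+1\}.
\]
The term \(I=\varnothing\) and all nonprimitive parts are of Tate type.  For
a nonempty proper subset \(I\), the primitive part has \(F^{N-k+1}=0\) by
Lemma~\ref{lem:hodge-numbers}.  The only remaining variation is
\(\HH(-k-r-1)\).  By exactness of the limit, \(T_g(k+1-N)\) is a factor of
\(\HH_{\lim}(-k-r-1)\).  Twisting by \(k+r+1\) proves the assertion.
\end{proof}

\section{Limits of \texorpdfstring{\(K\)}{K}-trivial varieties}
\label{sec:cy-limit}

A \emph{resolved \(K\)-trivial family} over a variety \(B\) is a smooth
projective morphism \(\cY\to B\), together with a fiberwise birational
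morphism to a flat projective family \(\overline{\cY}\to B\) of varieties with
canonical singularities and trivial canonical bundle.  Each fiber of \(\cY\)
has geometric genus one and Kodaira dimension zero.

\begin{proposition}[The \(K3\) condition]
\label{prop:cy-limit}
Consider a resolved \(K\)-trivial family of relative dimension \(c\geq2\) over
\(C^\circ\), and let \(H^c_{\lim}\) be the limit of its middle cohomology.  Let
\(T\) be an irreducible Hodge structure of weight two with \(T^{2,0}\neq0\).
If \(T(2-c)\) is a factor of \(H^c_{\lim}\), then \(T\) embeds in the second
cohomology of a projective \(K3\) surface.
\end{proposition}

\begin{proof}
After base change, the family has a projective semistable extension
\(\pi:\cY\to C\) \cite{KKMS73}.  Let \(Y_0\) be its central fiber, and let
\(Y^{[j]}\) be the disjoint union of the \((j+1)\)-fold intersections of
components of \(Y_0\).  Choose a generator \(\omega\) of the line bundle
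\(\pi_*\omega_{\cY/C}\), and let \(D\geq0\) be its divisor on \(\cY\).

\smallskip
\noindent\textbf{Step 1: a surface carrying \(T\).}
We use Steenbrink's description of the limit \cite{Ste76}; see also
\cite[Chapter~11]{PS08}.  It identifies
\[
  F^cH^c_{\lim}=H^0(Y_0,\omega_{Y_0})=\C\,\omega|_{Y_0}.
\]
The weight spectral sequence degenerates at \(E_2\) and has
\[
  E_1^{-j,\,q+j}
  =\bigoplus_{a\geq\max(0,-j)}
  H^{q-j-2a}\bigl(Y^{[j+2a]}\bigr)(-j-a),
  \qquad
  E_2^{-j,\,q+j}=\gr^W_{q+j}H^q_{\lim}.
\]
For \(j\geq0\), a section of \(\omega_{Y_0}\) lies in \(W_{c+j}\) exactly when
its residues on \(Y^{[j+1]}\) vanish.  Its residues on \(Y^{[j]}\) are then
holomorphic and represent its class in \(\gr^W_{c+j}\).

The factor \(T(2-c)\) has weight \(2c-2\) and nonzero \(F^c\).  Since
\(F^cH^c_{\lim}\) is a line, \(\omega|_{Y_0}\) lies in \(W_{2c-2}\), and its
class spans \(F^c\) of a copy of \(T(2-c)\) in \(\gr^W_{2c-2}\).  By
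semisimplicity, this copy lifts to the kernel of \(d_1\) in
\[
  E_1^{2-c,\,2c-2}
  =H^2\bigl(Y^{[c-2]}\bigr)(2-c)\oplus H^0\bigl(Y^{[c]}\bigr)(1-c).
\]
The terms with \(q=c-1\) have \(F^c=0\), and so does the image of \(d_1\) in
this group.  The lift of the class of \(\omega\) is therefore the tuple of
its residues \(\omega_S\) on the components \(S\) of \(Y^{[c-2]}\).

Choose \(S\) with \(\omega_S\neq0\).  It is a smooth projective surface, and
it is not contained in the support of \(D\).  Projection gives a nonzero
morphism \(T\to H^2(S)\), which is injective because \(T\) is irreducible.

\smallskip
\noindent\textbf{Step 2: the Kodaira dimension of \(S\).}
Over a dense open subset of \(C\), the variety \(\overline{\cY}\) has canonical
singularities and trivial canonical bundle.  A minimal model of \(\cY\) over
\(\overline{\cY}\) is then a good minimal model over this open subset.  For a
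klt variety, the existence of a good minimal model over a dense open subset of
the base implies its existence over the whole base, and the minimal model
program with ample scaling terminates
\cite[Theorem~1.1 and Corollary~2.9]{HX13}.  We obtain
\[
  \cY\dashrightarrow\cY',
  \qquad
  K_{\cY'}\sim_{\Q,C}0.
\]
The central fiber is trivial over \(C\), so this is also a
\((K_{\cY}+Y_0)\)-minimal model program.  Hence \((\cY',Y_0')\) is dlt.

We have \(K_{\cY}\sim_C D\).  At each step, every contracted curve meets the
transform of \(D\) negatively and is contained in it.  The map
\(\cY\dashrightarrow\cY'\) is thus an open embedding outside the support of
\(D\).  Consequently \(S\) is birational to a log canonical center \(S'\) of
\((\cY',Y_0')\).  By dlt adjunction \cite[Theorems~4.16 and~4.19]{Kol13}, the
surface \(S'\) is normal and
\[
  K_{S'}+\Delta\sim_{\Q}(K_{\cY'}+Y_0')|_{S'}\sim_{\Q}0
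\]
for some \(\Delta\geq0\).  For sufficiently divisible \(m\), it follows that
\[
  h^0(S,mK_S)\leq h^0(S',mK_{S'})
  \leq h^0\bigl(S',m(K_{S'}+\Delta)\bigr)=1.
\]
Since \(\omega_S\neq0\), we have \(\kappa(S)=0\) and \(p_g(S)=1\).

By the classification of surfaces, \(S\) is birational to a projective \(K3\)
surface or an abelian surface.  Lemma~\ref{lem:cover} embeds \(T\) in the
second cohomology of that surface.  In the abelian case, pass to the Kummer
surface.
\end{proof}

\section{The boundary obstruction}
\label{sec:obstruction}

\subsection{Associated varieties in families}

\begin{lemma}
\label{lem:spreading}
There are countably many varieties \(B_\nu\), each equipped with
\begin{enumerate}
\item a morphism \(B_\nu\to\mathcal P^\circ\);
\item a resolved \(K\)-trivial family \(\pi:\cY\to B_\nu\) of relative
dimension \(c\); and
\item a morphism of variations \(\phi:\HH\to R^c\pi_*\Q\) that is nonzero on
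\(F^c\) at every point, where \(\HH\) has fibers \(H_X\),
\end{enumerate}
such that every \(\bff\) for which \(X_{\bff}\) has an associated
\(K\)-trivial \(c\)-fold lies in the image of some \(B_\nu\).
\end{lemma}

\begin{proof}
By Section~\ref{sec:preliminaries}, it suffices to consider varieties \(Y\)
with canonical singularities and trivial canonical bundle.  A resolution of
such a variety is defined over a finitely generated extension of
\(\overline{\Q}\).  It is therefore a complex fiber of a resolved
\(K\)-trivial family over a smooth variety \(B\) defined over
\(\overline{\Q}\).  There are only countably many such families.

For each of them, consider on \(\mathcal P^\circ\times B\) the polarizable
integral variation of weight zero with rational fibers
\(\operatorname{Hom}(H_X,H^c(\widetilde Y))\).  By the theorem of Cattani,
Deligne and Kaplan \cite{CDK95}, its integral Hodge classes of bounded norm
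are parametrized by an algebraic variety that is finite over
\(\mathcal P^\circ\times B\).  Each irreducible component of this variety
carries a tautological morphism of variations, whose rank on \(F^c\) is
constant.  Take for the \(B_\nu\) the components on which this rank is one.
An embedding of \(H_X^{\tr}\) extends to \(H_X\) by semisimplicity, and a
multiple of the extension is integral.  This proves the last assertion.
\end{proof}

\subsection{Comparison of the two limits}

From now on, assume that \(3\mid d\).

\begin{theorem}[Boundary obstruction]
\label{thm:boundary-obstruction}
Let \(Z\subset\mathcal P^\circ\) be an irreducible subvariety whose closure
contains \(\bff_g\).  Suppose that the points of \(Z\) with an associated
\(K\)-trivial \(c\)-fold are not contained in a countable union of proper
closed subvarieties.  Then \(T_g\) embeds in the second cohomology of a
projective \(K3\) surface.
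\end{theorem}

\begin{proof}
By Lemma~\ref{lem:spreading} and Chevalley's theorem, the image of some
\(B_\nu\) contains a dense open subset \(Z'\) of \(Z\).  Choose an irreducible
curve in the closure of \(Z\) that passes through \(\bff_g\) and meets \(Z'\),
and then a curve in \(B_\nu\) dominating it.  (If \(Z\) is a point, use a
constant family.)  Normalizing gives a pointed curve \(C\) and a morphism
\(C^\circ\to B_\nu\) whose composite to \(\mathcal P\) extends to a family as
in \eqref{eq:arc}.

Pull back \(\cY\) and \(\phi\) to \(C^\circ\).  By
Proposition~\ref{prop:fano-limit}, \(T_g(2-c)\) is a factor of
\(\HH_{\lim}\).  It has \(F^c\neq0\), whereas \(F^c(\ker\phi)=0\).  It is
therefore a factor of
\[
  (\operatorname{im}\phi)_{\lim}\subset(R^c\pi_*\Q)_{\lim}.
\]
Proposition~\ref{prop:cy-limit} now gives the embedding.
\end{proof}

\begin{corollary}
\label{cor:very-general}
A very general \(X\) has no associated \(K\)-trivial variety of dimension
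\(c\).
\end{corollary}

\begin{proof}
Take \(Z=\mathcal P^\circ\), and choose \(g\) so that \(P_g\) contains no
nonzero Hodge class; a very general \(g\) has this property \cite{Has00}.  A
complement of \(T_g\) in \(P_g\) consists of Hodge classes, so \(T_g=P_g\) has
rank \(22\).  An embedding in the second cohomology of a projective \(K3\)
surface would be an isomorphism.  This is impossible, because that cohomology
contains an ample class.
\end{proof}

\begin{corollary}
\label{cor:sum}
Fix \(g\).  For a very general ternary cubic \(h\), the cubic sevenfold
\(X=V(g+h)\) has an associated \(K\)-trivial threefold if and only if \(T_g\)
embeds in \(H^2(S)\) for some projective \(K3\) surface \(S\).
\end{corollary}

\begin{proof}
The closure of the family of smooth cubics \(g+h\) contains
\(\bff_g=g+x_7x_8x_9\).  Necessity thus follows from
Theorem~\ref{thm:boundary-obstruction}.

Conversely, let \(E:=V(h)\subset\PP^2\).  By the Thom--Sebastiani theorem
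\cite[Section~8]{SS85}, \(P_g\otimes H^1(E)\) is a summand of \(H_X\).  Its
substructure \(T_g\otimes H^1(E)\) has nonzero \((3,0)\)-part, so it contains
\(H_X^{\tr}\).  If \(T_g\) embeds in \(H^2(S)\), then \(S\times E\) is
associated with \(X\).
\end{proof}

\section{Associated varieties of arbitrary dimension}
\label{sec:any-dimension}

In this section \(c\geq3\), and \(X\) is very general.

\subsection{Tensor indecomposability}

\begin{lemma}
\label{lem:monodromy}
All Hodge numbers \(h^{p,c-p}(H_X)\), \(0\leq p\leq c\), are nonzero.  The
Hodge group of \(H_X\) is the symplectic group of the polarization if \(c\) is
odd, and its special orthogonal group if \(c\) is even.  In particular, its
complex Lie algebra is simple, \(H_X=H_X^{\tr}\), and the Hodge endomorphisms
of \(H_X\) are scalars.
\end{lemma}

\begin{proof}
Up to twist, \(H_X\) is the vanishing cohomology of a hypersurface section of
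\(V(f_1,\ldots,f_r)\).  The monodromy acts absolutely irreducibly on it, and
is either finite or Zariski dense in the full isometry group
\cite[Section~4.4]{Del80}.  Irreducibility shows that no nonzero proper step
of the Hodge filtration is flat.  By Griffiths transversality, there is
therefore no gap in the Hodge numbers.  By the theorem of the fixed part, the
monodromy is infinite.

The Hodge group of a very general fiber contains the identity component of
the Zariski closure of the monodromy \cite[Proposition~7.5]{Del72}.  It is
also connected and preserves the polarization, so it is as stated.  For even
\(c\), the rank of \(H_X\) is at least \(c+1\geq5\), which gives simplicity.
\end{proof}

\begin{lemma}
\label{lem:tensor}
Let \(L_1,\ldots,L_s\) be effective polarizable Hodge structures of positive
weights \(w_1,\ldots,w_s\), with \(\sum w_i=c\).  If \(H_X\) embeds in
\(L_1\otimes\cdots\otimes L_s\), then \(s=1\).
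\end{lemma}

\begin{proof}
The complex Lie algebra of the Hodge group of \(\bigoplus L_i\) is reductive
and surjects onto that of \(H_X\).  Write it as
\(\mathfrak s\oplus\mathfrak r\), where \(\mathfrak r\) is the kernel of this
surjection.  It contains the element \(\theta=\theta'+\theta''\), with
\(\theta'\in\mathfrak s\) and \(\theta''\in\mathfrak r\), that acts by
\((p-q)/2\) on classes of type \((p,q)\).  Both summands act semisimply.

Call the difference between the largest and smallest eigenvalues of
\(\theta'\) on an \(\mathfrak s\)-module its \emph{width}.  Each irreducible
\(\mathfrak s\)-constituent of \(L_i\otimes\C\) occurs in an eigenspace of
\(\theta''\), so its width is at most \(w_i\).  The module \(H_X\otimes\C\)
has width \(c\).

By Lemma~\ref{lem:monodromy}, the adjoint module of \(\mathfrak s\) is the
symmetric or exterior square of \(H_X\otimes\C\).  Since \(H^{c,0}\) and
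\(H^{c-1,1}\) are nonzero, \(\operatorname{ad}\theta'\) has the eigenvalue
\(c-1\).  A corresponding eigenvector acts nontrivially on every nontrivial
\(\mathfrak s\)-module, because \(\mathfrak s\) is simple.  Every such module
thus has width at least \(c-1\).

Choose irreducible \(\mathfrak s\)-constituents \(R_i\) of \(L_i\otimes\C\)
such that \(H_X\otimes\C\) occurs in \(R_1\otimes\cdots\otimes R_s\).  If two
of them were nontrivial, we would have \(c\geq2(c-1)\), contrary to
\(c\geq3\).  Hence exactly one \(R_i\) is nontrivial, and it is isomorphic to
\(H_X\otimes\C\).  Then \(w_i\geq c\), which forces \(s=1\).
\end{proof}

\subsection{Reduction to dimension \texorpdfstring{\(c\)}{c}}

\begin{theorem}
\label{thm:any-dimension}
If \(3\mid d\) and \(c\geq3\), then a very general \(X\) has no associated
\(K\)-trivial variety.
\end{theorem}

\begin{proof}
Suppose that one exists.  By Theorem~\ref{thm:decomposition} and
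Lemmas~\ref{lem:cover} and~\ref{lem:monodromy}, \(H_X\) embeds in
\(H^c(\Pi)\), where
\[
  \Pi=A\times\prod\widetilde Y_i\times\prod\widetilde Z_j
\]
and the tildes denote resolutions.  Reflexive forms on a klt variety are the
holomorphic forms on any resolution \cite[Theorem~1.4]{GKKP11}.  Therefore
\(H^{c,0}(\Pi)\) is spanned by products of one-forms on \(A\), volume forms on
the \(\widetilde Y_i\), and two-forms on the \(\widetilde Z_j\).

Let \(R\subset H^c(\Pi)\) be the sum of the images of the cup products
\[
  L_1\otimes\cdots\otimes L_s\longrightarrow H^c(\Pi),
\]
where each \(L_l\) is one of \(H^1(A)\), \(H^{\dim Y_i}(\widetilde Y_i)\) and
\(H^2(\widetilde Z_j)\).  The quotient \(H^c(\Pi)/R\) has no \((c,0)\)-part.
Since \(H_X\) is irreducible, it lies in \(R\).  By semisimplicity, it embeds
in one of these tensor products.

Lemma~\ref{lem:tensor} gives \(s=1\).  As \(c\geq3\), the single factor is
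\(H^c(\widetilde Y_i)\) for some \(Y_i\) of dimension \(c\).  This contradicts
Corollary~\ref{cor:very-general}.
\end{proof}

Adding a boundary divisor does not produce \(H_X\) either.  Let
\((Y,\Delta)\) be a projective klt pair with \(K_Y+\Delta\sim_{\Q}0\), and let
\(e\geq1\) be minimal such that \(e(K_Y+\Delta)\) is a principal divisor.  The
corresponding cyclic cover \(Y'\to Y\) has degree \(e\) and carries a
tautological top form.  This form is holomorphic on a resolution and
transforms by a primitive character of the Galois group.  The
\emph{transcendental Hodge structure} of the pair is the smallest Hodge
substructure of the cohomology of that resolution whose complexification
contains the form.

\begin{corollary}
\label{cor:pairs}
If \(3\mid d\) and \(c\geq3\), then, for very general \(X\), the Hodge
structure \(H_X\) is not the transcendental Hodge structure of any such pair.
\end{corollary}

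\begin{proof}
Otherwise the Galois group would act faithfully on \(H_X\) by Hodge
automorphisms.  Lemma~\ref{lem:monodromy} gives \(e\leq2\).  Every nonzero
coefficient of \(\Delta\) is then \(1/2\), and \(K_{Y'}\) is the pullback of
\(K_Y+\Delta\).  Thus \(Y'\) is a \(K\)-trivial variety associated with \(X\),
contrary to Theorem~\ref{thm:any-dimension}.
\end{proof}

\section{Comparison with earlier work}
\label{sec:comparison}

\paragraph*{Results already available.}
For \(c=2\), Corollary~\ref{cor:very-general} is the familiar rank count for
cubic fourfolds; see \cite{Has00}.  Park \cite{Par25} determines the extreme
factor, or \emph{core}, of the limit of any smoothing of a hypersurface of
Calabi--Yau type with \((k-1)\)-Du Bois singularities.  His examples include
the cubic sevenfold \(g+x_7x_8x_9\) with \(g\) the Fermat cubic.  The Hodge
structure of a cubic fourfold also appears in Kim's calculations for singular
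cubic sevenfolds \cite[Example~1.7]{Kim26}.  Lemma~\ref{lem:knorrer} is a
cohomological form of Kn\"orrer periodicity.

Proposition~\ref{prop:cy-limit} belongs to the theory of sources of log
canonical centers \cite{Kol13}, whose relation with limit Hodge structures is
developed in \cite{BFMT25}.  We have included a proof of the case that we
need.  For Calabi--Yau threefolds, the appearance of \(K3\) or abelian
surfaces in these limits is also discussed, from the viewpoint of string
theory, in \cite{HMWW25}.

\paragraph*{Additional results of the present paper.}
The new results are Theorem~A for \(c\geq3\) and Corollary~\ref{cor:pairs}.
They rest on using the \(K3\) condition at one boundary point as an
obstruction for the smooth members of a family.  The tuples
\eqref{eq:boundary-tuple} supply such a point for every type with
\(3\mid d\), and Proposition~\ref{prop:fano-limit} treats them without any
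analysis of their singularities.

Park \cite{Par25} conjectures that moduli spaces of hypersurfaces of
Calabi--Yau type have Hodge-theoretic compactifications like those constructed
in \cite{BFMT25} for klt log Calabi--Yau pairs.  By
Corollary~\ref{cor:pairs}, for \(3\mid d\) and \(c\geq3\) this conjecture
cannot be proved by identifying \(H_X\) with the transcendental Hodge structure
of such a pair.

\paragraph*{Cases not settled here.}
The construction of \(\bff_g\) requires \(3\mid d\), and we prove nothing for
other degrees.  Iliev and Manivel \cite{IM15} list three complete intersections
of Calabi--Yau threefold type in weighted projective spaces.  Theorem~A settles
the cubic sevenfold and the \((2,3)\) fivefold.  It does not cover the third,
the double quartic fivefold.

\end{document}
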